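\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\zcl}{\operatorname{zcl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\rConf}{\operatorname{rConf}}
\newcommand{\tfiber}{\operatorname{tfiber}}
\newcommand{\hofiber}{\operatorname{hofiber}}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
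\pagestyle{plain}
\title{Topological complexity of $r$-configuration spaces and of complex hyperplane complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $r$-configuration space of $k$ points in $\R^n$ consists of the ordered $k$-tuples in which no $r$ points coincide. For $k>r\ge 3$ and $n\ge 2$ we show that its Lusternik--Schnirelmann category is $\lfloor k/r\rfloor$ and its $s$-th topological complexity is $s\lfloor k/r\rfloor$. The proof rests on the connectivity of the total fibers of a diagram of arrangement complements. We also determine the $s$-th topological complexity of the complement of every complex hyperplane arrangement. It equals the zero-divisor cup length, as conjectured by Yuzvinsky, and it is given by an explicit formula in terms of the matroid.
\end{abstract}

\maketitle
\tableofcontents
\parskip=5pt
\parindent=0cm

\section{Introduction}

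Let $X$ be a connected CW complex, and let $s\ge 2$. A \textit{motion planner} on a subset $U\subset X^s$ is a continuous rule that assigns to each $(x_1,\dots,x_s)\in U$ a path in $X$ from $x_1$ to each of $x_2,\dots,x_s$. The \textit{$s$-th topological complexity} $\TC_s(X)$ is the least $m$ such that $X^s$ is covered by $m+1$ open sets with motion planners. It was introduced by Farber \cite{Far} for $s=2$ and by Rudyak \cite{Rud} in general. It satisfies
\begin{equation}\label{eq:bounds}
\zcl_s(X)\le \TC_s(X)\le s\cdot\cat(X),
\end{equation}
see \cite{BGRT}. Here $\cat$ is the Lusternik--Schnirelmann category, normalized to vanish on a point. The \textit{zero-divisor cup length} $\zcl_s(X)$ is the length of the longest non-zero product of classes in $\Ho^*(X^s;\C)$ that vanish on the diagonal.

This paper is about the case when $X$ is the complement of an arrangement of subspaces. The model for our results is the following calculation \cite{FY}, \cite{FG}, \cite{GG}.

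\begin{thm}[Topological complexity of configuration spaces]
Let $k,n\ge 2$. Then $\TC_s(\Conf(k,\R^n))$ is $s(k-1)$ if $n$ is odd, and $s(k-1)-1$ if $n$ is even.
\end{thm}

There are two standard generalizations of configuration spaces for which only partial answers were available.

The first is the \textit{$r$-configuration space}, or \textit{no $r$-equal} space, $\rConf(k,\R^n)$. Its points are the $k$-tuples in $\R^n$ with no $r$ equal entries. The case $n=1$ was settled by Gonz\'alez, Le\'on-Medina and Roque-M\'arquez \cite{GLR}. For $n\ge 2$, Gonz\'alez and Le\'on-Medina \cite{GL} extracted lower bounds from the cohomology ring found in \cite{DT}. They showed that the bounds are sharp when the dimension of the space is small compared to its connectivity. For fixed $r$ and $n$ this happens for only finitely many $k$. Our first result removes the restriction.

\begin{thm}\label{thm:rconf}
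Let $k>r\ge 3$, $n\ge 2$ and $s\ge 2$. Then
\[
\cat(\rConf(k,\R^n))=\left\lfloor \frac kr\right\rfloor
\qquad\text{and}\qquad
\TC_s(\rConf(k,\R^n))=s\left\lfloor \frac kr\right\rfloor .
\]
\end{thm}

The second generalization is the complement $M(\calA)$ of a finite set $\calA$ of complex hyperplanes. Yuzvinsky conjectured that for these spaces the first inequality in \eqref{eq:bounds} is always an equality \cite{Yuz07}, \cite{Yuz16}. As far as we know, this had been verified only for special classes. These include reflection arrangements \cite{FY}, \cite{Yuz16}, arrangements in general position \cite{Yuz07}, \cite{CP}, and certain graphic arrangements \cite{Fie}. Our second result proves the conjecture.

\begin{thm}\label{thm:hyper}
Let $\calA$ be a finite set of affine hyperplanes in $\C^\ell$, and let $s\ge 2$. Then $\TC_s(M(\calA))=\zcl_s(M(\calA))$. If all the hyperplanes pass through the origin, then
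\begin{equation}\label{eq:formula}
\TC_s(M(\calA))=\min_{\calA=\calA_1\sqcup\dots\sqcup\calA_m}\ \sum_{i=1}^m\bigl(s\cdot\rk\calA_i-1\bigr).
\end{equation}
The minimum is over all partitions of $\calA$ into non-empty blocks, and $\rk\calA_i$ is the complex codimension of the intersection of the hyperplanes in $\calA_i$. For a general $\calA$, one applies \eqref{eq:formula} to the cone of $\calA$ and subtracts $s-1$.
\end{thm}

\begin{rems}\hfill
\begin{enumerate}
\item The space $\rConf(k,\R^n)$ is contractible for $k<r$, and is equivalent to a sphere for $k=r$. So Theorem~\ref{thm:rconf} completes the calculation for $r$-configuration spaces.
\item By Theorem~\ref{thm:hyper}, $\TC_s(M(\calA))$ depends only on the combinatorics of $\calA$. The homotopy type of $M(\calA)$ does not have this property \cite{Ryb}.
\item Let $\calA$ be the arrangement of a graph, and let $s=2$. By \cite{LY}, the number \eqref{eq:formula} is the rank of the graph in the generic rigidity matroid of the plane.
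\end{enumerate}
\end{rems}

Let us describe the proofs. In both theorems the difficulty lies in the upper bound. We obtain it by spreading the problem over a diagram of arrangement complements, and then comparing connectivity with dimension.

The idea behind Theorem~\ref{thm:rconf} comes from the work of Arone and \v Sar\v cevi\'c \cite{AS} on the homological Taylor tower for $r$-immersions. They consider the cube of $r$-configuration spaces whose maps forget points, and they show that it splits. As a result, the cohomology of its stable total fiber consists of the Goresky--MacPherson summands that do not come from a smaller configuration space. So the total fiber is much more highly connected than the spaces in the cube.

We use this idea with the cube replaced by the whole intersection lattice. The total fiber at an element $x$ of the lattice then carries a single summand. As $n$ grows, its connectivity increases at the same rate as the dimension of the space attached to $x$. The dependence on $n$ therefore cancels from an obstruction problem that is solved one lattice element at a time. The argument applies to any finite set $\calA$ of proper linear subspaces of a real vector space $V$. Write $\calA^n$ for the arrangement of the subspaces $A^n\subset V^n$, where $A\in\calA$.

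\begin{thm}\label{thm:general}
Let $\calA$ be non-empty. Suppose that the reduced integral homology of $M(\calA)$ vanishes in degrees less than $a$, where $a\ge 1$, and that its integral cohomology vanishes in degrees greater than $b$. Then $\cat(M(\calA^n))\le\lfloor b/a\rfloor$ for every $n\ge 2$.
\end{thm}

For coordinate arrangements with $b<2a$, this should be compared with the theorem of Iriye and Kishimoto on neighborly complexes \cite{IK}.

Complements of complex hyperplanes are not simply connected, and the estimate of total fibers does not apply to them. For Theorem~\ref{thm:hyper} we need a further idea, which lowers the dimension instead of raising the connectivity. We move from $x_1$ to $x_j$ inside the complex line through these points. The positions of the hyperplanes on these lines define a map from $M(\calA)^s$ to an affine variety $Z$. We show that all the obstructions lie in the cohomology of $Z$ with constructible coefficients, and that $\dim_\C Z$ is at most the zero-divisor cup length. Artin's vanishing theorem then finishes the proof.

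\subsubsection*{Organization of the paper}
Section~\ref{S:Prereq} collects the results that we quote. In Section~\ref{S:GM} we calculate the stable total fibers of the diagram of complements. In Section~\ref{S:Conn} we carry the resulting estimate over to smash products, loop spaces and unstable total fibers. Theorems~\ref{thm:general} and~\ref{thm:rconf} are proved in Section~\ref{S:Cat}.

In Section~\ref{S:Sheaves} we construct local sections of sheaves on affine varieties, and in Section~\ref{S:Hyper} we use them to prove Theorem~\ref{thm:hyper}. Section~\ref{S:Further} lists some questions.

\section{Prerequisites}\label{S:Prereq}

Homology and cohomology have integer coefficients unless others are indicated.

\subsection{Diagrams over a finite poset}
Let $L$ be a finite poset. An \textit{$L$-diagram} is a contravariant functor $E$ from $L$ to pointed spaces or to spectra. Thus there is a map $E(x)\to E(y)$ whenever $y\le x$.

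\begin{defin}(Total fiber)
The \textit{total fiber of $E$ at $x\in L$} is
\[
\tfiber_xE=\hofiber\Bigl(E(x)\to\holim_{y<x}E(y)\Bigr).
\]
\end{defin}

At the top of a Boolean lattice this is the usual total fiber of a cube. We need three standard facts.
\begin{itemize}
\item[(D1)] If $Q\subset L$ is closed downwards and $x$ is maximal in $Q$, then the homotopy fiber of $\holim_QE\to\holim_{Q\setminus\{x\}}E$ is naturally equivalent to $\tfiber_xE$.
\item[(D2)] There is a constant $C$, depending only on $L$, such that an objectwise $N$-connected map of $L$-diagrams induces $(N-C)$-connected maps of total fibers and of homotopy limits over subposets.
\item[(D3)] For spectra, $\tfiber_x$ preserves fibration sequences. It commutes with homotopy orbits and with smash product with a fixed spectrum.
\end{itemize}

\subsection{The Ganea fibration}
For a connected pointed CW complex $Y$, let $G_qY\to Y$ be the fiberwise join of $q+1$ copies of the based path fibration. It is natural in $Y$, and its fiber $F_qY$ is naturally equivalent to $\Sigma^q(\Omega Y)^{\wedge(q+1)}$. It has a homotopy section if and only if $\cat(Y)\le q$. See \cite{CLOT}.

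\subsection{Two Taylor towers}
We use two towers from Goodwillie's homotopy calculus \cite{GoII}, \cite{GoIII}. Both are natural in a pointed space $Y$, and both have a contractible zeroth stage. If $Y$ is simply connected, then in both cases the connectivity of the map from the functor to the $j$-th stage tends to infinity with $j$.
\begin{itemize}
\item[(T1)] The tower of $\Sigma^\infty\Omega Y$ has $j$-th layer $\Sigma^{-j}\Sigma^\infty Y^{\wedge j}$ \cite{Aro}.
\item[(T2)] The tower $\{P_jY\}$ of the identity functor has $j$-th layer $\Omega^\infty D_jY$, where
\[
D_jY=(\partial_j\wedge\Sigma^\infty Y^{\wedge j})_{h\Sigma_j}.
\]
Non-equivariantly, the spectrum $\partial_j$ is a wedge of spheres of dimension $1-j$ \cite{Joh}.
\end{itemize}

\subsection{Constructible sheaves}\label{SS:sheaves}
Let $Z$ be a complex affine variety with its classical topology. A sheaf of sets or of abelian groups on $Z$ is \textit{weakly constructible} if it is locally constant on each piece of some finite partition of $Z$ into Zariski locally closed sets. We call the pieces strata. No finiteness is required of the stalks.

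\begin{thm}[Artin vanishing; see {\cite[\S1]{Nor}} and {\cite[Theorem 10.3.8]{KS}}]\label{thm:artin}
If $\calF$ is a weakly constructible sheaf of abelian groups on $Z$, then $\Ho^i(Z;\calF)=0$ for $i>\dim_\C Z$.
\end{thm}

The variety $Z$ has a locally finite triangulation in which each stratum is a union of open simplices \cite{Loj}. Sheaves that are constant on open simplices correspond to covariant functors on the poset of simplices. The value $\calF(\sigma)$ is the set of sections over the open star of $\sigma$, which is also the stalk at any interior point of $\sigma$. Such a sheaf is locally constant on the strata if and only if $\calF(\sigma)\to\calF(\tau)$ is bijective whenever $\sigma\le\tau$ have their interiors in the same stratum. For a sheaf of abelian groups, $\Ho^*(Z;\calF)$ is the cohomology of the simplicial cochain complex
\begin{equation}\label{eq:cochains}
C^i(\calF)=\prod_{\dim\sigma=i}\calF(\sigma).
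\end{equation}
Indeed, this is the \v Cech complex of the cover by open stars of vertices, and open stars of simplices are acyclic \cite[\S8.1]{KS}.

\section{The diagram of complements of a subspace arrangement}\label{S:GM}

Fix $\calA$, $V$, $a$, $b$ and $n$ as in Theorem~\ref{thm:general}. We may assume that no member of $\calA$ contains another.

Let $L$ be the lattice of intersections of members of $\calA$, ordered by reverse inclusion. Its least element is $\hat0=V$, its greatest element is denoted by $\hat1$, and the join $x\vee y$ is the intersection. Let $c(x)$ be the codimension of $x$ in $V$, and put
\[
w(x)=(n-1)\,c(x).
\]
The function $w$ is non-negative and increasing, and
\begin{equation}\label{eq:subadd}
w(x\vee y)\le w(x)+w(y).
\end{equation}

For $x\in L$ define
\[
X(x)=V^n\setminus\bigcup_{A\in\calA,\ A\supseteq x}A^n .
\]
This is the complement of an arrangement with intersection lattice $[\hat0,x]$. We have $X(\hat0)=V^n$ and $X(\hat1)=M(\calA^n)$. After a choice of basepoint in $X(\hat1)$, the inclusions make $X$ an $L$-diagram.

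For $y>\hat0$, let $\Delta(\hat0,y)$ be the order complex of the open interval, and put
\[
K^i_n(y)=\widetilde\Ho_{nc(y)-2-i}\,\Delta(\hat0,y).
\]

\begin{thm}[Goresky--MacPherson formula]\label{thm:GM}
For every $n\ge 1$ there are isomorphisms
\[
\widetilde\Ho^i(X(x))\cong\bigoplus_{\hat0<y\le x}K^i_n(y),\qquad x\in L,
\]
under which the maps of the diagram $X$ induce the inclusions of summands.
\end{thm}

The formula is from \cite[Part III]{GM}. For its naturality see \cite[Corollary 2.1]{Hu}. Naturality is also visible in the decomposition of \cite{ZZ}, if one uses the same generic points on the elements of $L$ for all $x$.

The next lemma is the lattice version of the calculation for cubes in \cite[Sections 5 and 7]{AS}.

\begin{lemma}\label{lem:split}
For $x>\hat0$ there is an isomorphism $\Ho^i(\tfiber_x\Sigma^\infty X)\cong K^i_n(x)$.
\end{lemma}

\begin{proof}
Let $Q=\{y\in L: y<x\}$. Cochains take finite homotopy limits of spectra to homotopy colimits. So there is a spectral sequence that starts with the derived colimits of $y\mapsto\widetilde\Ho^*(X(y))$ over $Q$ and converges to $\Ho^*(\holim_Q\Sigma^\infty X)$.

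By Theorem~\ref{thm:GM}, this functor on $Q$ is a direct sum indexed by the elements $z$ with $\hat0<z<x$. The summand indexed by $z$ has the constant value $K^*_n(z)$ on $\{y\ge z\}$ and is zero elsewhere. It is a left Kan extension from the single object $z$. Hence its colimit is $K^*_n(z)$ and its higher derived colimits vanish.

It follows that the map $\Ho^*(\holim_Q\Sigma^\infty X)\to\widetilde\Ho^*(X(x))$ is the inclusion of the summands with $z<x$. The long exact sequence identifies the cohomology of the total fiber with the remaining summand.
\end{proof}

\begin{prop}\label{prop:stable}
For every $x\in L$ the following hold.
\begin{enumerate}
\item The space $X(x)$ is simply connected.
\item For every abelian group $\pi$, we have $\Ho^i(X(x);\pi)=0$ when $i>w(x)+b$.
\item We have $\pi_i(\tfiber_x\Sigma^\infty X)=0$ when $i<w(x)+a$.
\end{enumerate}
Moreover, $b\ge a$.
\end{prop}

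\begin{proof}
Each $A\in\calA$ is an atom of $L$, so it contributes an infinite cyclic summand to $\widetilde\Ho^{c(A)-1}(M(\calA))$. Thus $1\le a\le c(A)-1\le b$. In particular $A^n$ has codimension at least $4$, which gives (1).

The other assertions are clear for $x=\hat0$. For $y>\hat0$ we have
\[
K^i_n(y)=K_1^{i-w(y)}(y),
\]
and the right side is a direct summand of $\widetilde\Ho^{i-w(y)}(M(\calA))$. So $K^i_n(y)=0$ for $i>w(y)+b$. Since $w$ is increasing and $X(x)$ is equivalent to a finite complex, (2) follows from Theorem~\ref{thm:GM} and universal coefficients.

Similarly, $K^i_n(x)$ is zero for $i<w(x)+a$ and torsion-free for $i=w(x)+a$. The spectrum $\tfiber_x\Sigma^\infty X$ is finite. By Lemma~\ref{lem:split}, its homology vanishes in degrees less than $w(x)+a$. The Hurewicz theorem gives (3).
\end{proof}

\section{Connectivity of total fibers}\label{S:Conn}

We keep the lattice $L$ and the function $w$. Our goal is to pass from Proposition~\ref{prop:stable} to an estimate for the fibers of the Ganea fibrations. A passage from stable to unstable estimates, by way of a cobar construction, is proposed in \cite[Section 10]{AS}. We will use the towers (T1) and (T2).

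\begin{defin}(Level)
An $L$-diagram of spectra $E$ has \textit{level at least $m$} if $\pi_i(\tfiber_xE)=0$ for all $x\in L$ and all $i<w(x)+m$.
\end{defin}

Thus $\Sigma^\infty X$ has level at least $a$. By (D3), the diagrams of level at least $m$ are closed under extensions and under homotopy orbits, and suspension raises the level by one.

\begin{lemma}\label{lem:smash}
If $E$ and $E'$ have levels at least $m$ and $m'$, then their objectwise smash product has level at least $m+m'$.
\end{lemma}

\begin{proof}
For $z\in L$ and a spectrum $W$, let $C_z(W)$ be the diagram that is constant with value $W$ on $\{y\ge z\}$ and trivial elsewhere. It is a right Kan extension from $z$, so its homotopy limit over any subposet containing $z$ is $W$. Hence $\tfiber_xC_z(W)$ is $W$ for $x=z$, and is contractible for $x\ne z$.

Number the elements $z_1,\dots,z_N$ of $L$ so that each set $L_j=\{z_1,\dots,z_j\}$ is closed downwards. Define diagrams $R_jE$ by
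\[
R_jE(y)=\holim_{z\in L_j,\ z\le y}E(z).
\]
Then $R_0E$ is trivial and $R_NE\simeq E$. By (D1), the homotopy fiber of $R_jE\to R_{j-1}E$ is equivalent to $C_{z_j}(\tfiber_{z_j}E)$. So $E$ is an iterated extension of the diagrams $C_z(\tfiber_zE)$, and similarly for $E'$.

It follows that $E\wedge E'$ is an iterated extension of the diagrams
\[
C_z(\tfiber_zE)\wedge C_{z'}(\tfiber_{z'}E')\simeq C_{z\vee z'}(\tfiber_zE\wedge\tfiber_{z'}E').
\]
The last smash product has no homotopy in degrees less than $w(z)+w(z')+m+m'$. By \eqref{eq:subadd}, each of these diagrams has level at least $m+m'$.
\end{proof}

\begin{lemma}\label{lem:loop}
The diagram $\Sigma^\infty\Omega X$ has level at least $a-1$.
\end{lemma}

\begin{proof}
Apply (T1) objectwise. By Lemma~\ref{lem:smash}, the $j$-th layer has level at least $j(a-1)$, and $j(a-1)\ge a-1$. So every stage of the tower has level at least $a-1$. The spaces $X(x)$ are simply connected. By (D2), any given homotopy group of $\tfiber_x\Sigma^\infty\Omega X$ can therefore be calculated at a finite stage.
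\end{proof}

\begin{lemma}\label{lem:unstable}
Let $F$ be an $L$-diagram of simply connected spaces such that $\Sigma^\infty F$ has level at least $m\ge1$. Then for every $x\in L$ the space $\holim_{y<x}F(y)$ is connected, and $\tfiber_xF$ is $(w(x)+m-1)$-connected.
\end{lemma}

\begin{proof}
Apply (T2) objectwise. By Lemma~\ref{lem:smash} and (D3), the diagram $D_jF$ has level at least $jm+1-j$, which is at least $m$.

Let $Q=\{y<x\}$. By (D1), the spectrum $\holim_QD_jF$ is an iterated extension of the spectra $\tfiber_yD_jF$ with $y\in Q$. These have no homotopy in degrees $\le0$, because $w(y)+m\ge1$. So the fiber in the sequence
\[
\Omega^\infty\holim_QD_jF\to\holim_QP_jF\to\holim_QP_{j-1}F
\]
is connected. By induction on $j$, all the spaces $\holim_QP_jF$ are connected.

In the same way, the fibration sequences
\[
\Omega^\infty\tfiber_xD_jF\to\tfiber_xP_jF\to\tfiber_xP_{j-1}F
\]
show that all the spaces $\tfiber_xP_jF$ are $(w(x)+m-1)$-connected. Now take $j$ large and apply (D2) to the map $F\to P_jF$.
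\end{proof}

\begin{prop}\label{prop:ganea}
Let $q\ge1$ and $x\in L$. Then $\holim_{y<x}F_qX(y)$ is connected, and
\[
\pi_i(\tfiber_xF_qX)=0\qquad\text{for } i<w(x)+(q+1)a-1 .
\]
\end{prop}

\begin{proof}
The spaces $F_qX(y)\simeq\Sigma^q(\Omega X(y))^{\wedge(q+1)}$ are suspensions of connected spaces, so they are simply connected. By Lemmas~\ref{lem:smash} and~\ref{lem:loop}, the diagram $\Sigma^\infty F_qX$ has level at least
\[
q+(q+1)(a-1)=(q+1)a-1\ge1 .
\]
So Lemma~\ref{lem:unstable} applies.
\end{proof}

\section{Category and complexity of $r$-configuration spaces}\label{S:Cat}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $q=\lfloor b/a\rfloor$, so that $q\ge1$ and $(q+1)a>b$. We will construct a homotopy section of the whole map of diagrams $G_qX\to X$.

Choose an objectwise weak equivalence $X\to X'$ to a Reedy fibrant diagram. Factor $G_qX\to X'$ as an objectwise weak equivalence $G_qX\to G'$ followed by a Reedy fibration $G'\to X'$. This means that for every $x$ the map
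\begin{equation}\label{eq:matching}
G'(x)\to B(x):=X'(x)\times_{\lim_{y<x}X'(y)}\ \lim_{y<x}G'(y)
\end{equation}
is a fibration.

The fiber $F'$ of $G'\to X'$ over the basepoint is a Reedy fibrant diagram equivalent to $F_qX$. So its limit over $\{y<x\}$ is a homotopy limit. The projection $B(x)\to X'(x)$ is a fibration with fiber $\lim_{y<x}F'(y)$. By Proposition~\ref{prop:ganea}, $B(x)$ is connected. Hence every fiber of \eqref{eq:matching} is weakly equivalent to the fiber over the basepoint, which is $\tfiber_xF_qX$.

We now lift $X\to X'$ to a map of diagrams $X\to G'$, working upwards in $L$. At $\hat0$ all the spaces are weakly contractible, so a lift exists. Let $x>\hat0$, and suppose that compatible lifts have been chosen at all $y<x$. They define a map $X(x)\to B(x)$, which we have to lift along \eqref{eq:matching}. Both $X(x)$ and the fiber are simply connected. So the obstructions lie in the groups
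\[
\Ho^{i+1}\bigl(X(x);\ \pi_i(\tfiber_xF_qX)\bigr).
\]
By Proposition~\ref{prop:ganea}, the coefficients vanish unless $i+1\ge w(x)+(q+1)a$. In that case $i+1>w(x)+b$, and the cohomology vanishes by Proposition~\ref{prop:stable}. So the lift exists.

At $x=\hat1$ we obtain a homotopy section of $G_qM(\calA^n)\to M(\calA^n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rconf}]
Write $q=\lfloor k/r\rfloor$ and $Y=\rConf(k,\R^n)$. Let $\calA$ consist of the subspaces of $\R^k$ on which $r$ given coordinates agree. Then $Y=M(\calA^n)$. The space $M(\calA)=\rConf(k,\R)$ is connected, since $r\ge3$. Bj\"orner and Welker \cite{BW} proved that its cohomology is free and is concentrated in the degrees $t(r-2)$ with $0\le t\le q$. So Theorem~\ref{thm:general} applies with $a=r-2$ and $b=q(r-2)$, and gives $\cat(Y)\le q$.

By \eqref{eq:bounds}, both assertions will follow if $\zcl_s(Y)\ge sq$. This lower bound is due to \cite{GL}. We include a short proof.

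Let $e=(r-1)n-1$. For each $r$-element subset $I\subset\{1,\dots,k\}$, let $u_I\in\Ho^e(Y;\C)$ be the pullback of a generator along the projection $Y\to\rConf(I,\R^n)\simeq S^e$. For $1\le i\le q$, put
\[
I_i=\{(i-1)r+1,\dots,ir\},\qquad J_i=I_i+1 \pmod k .
\]
The sets $I_i$ are pairwise disjoint, and so are the sets $J_i$. Since $k>r$, no $I_i$ is equal to any $J_j$.

Choose disjoint balls in $\R^n$, one for each $I_i$ and one for each remaining label. Let the points labelled by $I_i$ move in their ball through a sphere that generates $\Ho_e(\rConf(I_i,\R^n))$. Keep each remaining point at the center of its ball. This defines a map $\phi\colon(S^e)^q\to Y$, and $\phi^*u_{I_i}$ is a generator coming from the $i$-th factor. For any other $r$-element set $I$, the points labelled by $I$ do not all lie in the same ball. The map to $\rConf(I,\R^n)$ then factors through a product of balls, so $\phi^*u_I=0$. Define $\psi\colon(S^e)^q\to Y$ in the same way from the sets $J_i$.

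Write $u^{(j)}$ for the pullback of $u$ from the $j$-th factor of $Y^s$. The $sq$ classes
\[
u_{I_i}^{(1)}-u_{I_i}^{(2)},\qquad u_{J_i}^{(j)}-u_{J_i}^{(1)}\qquad(1\le i\le q,\ \ 2\le j\le s)
\]
vanish on the diagonal. Under $\phi\times\psi\times\dots\times\psi$ they pull back to generators coming from the $sq$ different factors of $(S^e)^{sq}$. So their product is non-zero.
\end{proof}

\section{Sections of constructible sheaves on an affine variety}\label{S:Sheaves}

We now turn to hyperplanes. A classical argument of Schwarz \cite{Sch} shows that a covering space of a $d$-dimensional complex has sections over $d+1$ open sets that cover the base. We need a version for sheaves that are not locally constant.

\begin{prop}\label{prop:cover}
Let $Z$ be a complex affine variety of dimension $d\ge2$. Let $\calP$ be a weakly constructible sheaf of sets on $Z$ with non-empty stalks. Then $Z$ is covered by $d+1$ open sets over each of which $\calP$ has a section.
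\end{prop}

\begin{proof}
Triangulate $Z$ as in Section~\ref{SS:sheaves}. For a closed simplex $\sigma$, let $J(\sigma)$ be the join of $d+1$ copies of the discrete set $\calP(\sigma)$. This is a $(d-1)$-connected simplicial complex. In particular it is simply connected, so its homotopy groups do not depend on a basepoint.

Thus for $i\ge2$ we have a functor $\sigma\mapsto\pi_iJ(\sigma)$, and hence a sheaf $\calF_i$ of abelian groups on $Z$. A bijection $\calP(\sigma)\to\calP(\tau)$ induces an isomorphism $\calF_i(\sigma)\to\calF_i(\tau)$. So $\calF_i$ is weakly constructible.

We first construct maps $g_\sigma\colon\sigma\to J(\sigma)$ such that for $\sigma\le\tau$ the restriction $g_\tau|_\sigma$ is the composite of $g_\sigma$ with $J(\sigma)\to J(\tau)$. We use induction on skeleta. Suppose that the maps are defined on all simplices of dimension at most $i$. For each $(i+1)$-simplex $\tau$ they assemble to a map $\partial\tau\to J(\tau)$. If $i<d$, this map extends over $\tau$.

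If $i\ge d$, the homotopy classes of these maps form an element $o\in C^{i+1}(\calF_i)$ of the complex \eqref{eq:cochains}. For each $(i+2)$-simplex $\rho$ we have a map from the $i$-skeleton of $\rho$ to $J(\rho)$. The homotopy addition theorem, applied to this map, shows that $\delta o(\rho)=0$. So $o$ is a cocycle. By Theorem~\ref{thm:artin} we have $o=\delta\beta$ for some $\beta\in C^i(\calF_i)$. On each $i$-simplex $\sigma$, change $g_\sigma$ relative to $\partial\sigma$ by the element $-\beta(\sigma)\in\pi_iJ(\sigma)$. This replaces $o$ by $o-\delta\beta=0$, so the maps now extend over the $(i+1)$-simplices. The induction ends in dimension $2d$.

For $t$ in the interior of $\sigma$, write
\[
g_\sigma(t)=\sum_{h=0}^d\mu_h(t)\,p_h(t)
\]
in join coordinates. Here $p_h(t)\in\calP(\sigma)=\calP_t$ is defined when $\mu_h(t)>0$. The maps $J(\sigma)\to J(\tau)$ preserve the coordinates $\mu_h$. So each $\mu_h$ is continuous on every closed simplex, and hence on $Z$. The open sets $W_h=\{\mu_h>0\}$ cover $Z$.

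It remains to check that $p_h$ is a section of $\calP$ over $W_h$. Let $t\in W_h$ be interior to $\sigma$. For each of the finitely many $\tau\ge\sigma$, the $h$-th label of $g_\tau$ is constant near $t$. Its value is the image of $p_h(t)$ in $\calP(\tau)$. Thus near $t$ the function $p_h$ agrees with the section over the open star of $\sigma$ determined by $p_h(t)$.
\end{proof}

\section{Complements of complex hyperplane arrangements}\label{S:Hyper}

Let $\calA$ be a finite set of affine hyperplanes in $\C^\ell$, and let $M=M(\calA)$. For each $H\in\calA$ choose an affine function $\alpha_H$ with zero set $H$. Define
\[
f\colon M^s\to(\C^*)^{\calA\times\{2,\dots,s\}},\qquad f_{H,j}(x_1,\dots,x_s)=\frac{\alpha_H(x_j)}{\alpha_H(x_1)} .
\]
Let $Z$ be the Zariski closure of the image of $f$ in the torus. It is an affine variety, and we denote its complex dimension by $d$. We will show that $\zcl_s(M)=\TC_s(M)=d$.

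Let $\omega_H=\mathrm d\alpha_H/\alpha_H$, and let $\omega_H^{(j)}$ be its pullback from the $j$-th factor of $M^s$. Put
\[
\eta_{H,j}=\omega_H^{(j)}-\omega_H^{(1)}=\mathrm df_{H,j}/f_{H,j}.
\]
The number $d$ is the generic rank of the differential of $f$. So it is the dimension of the span of the forms $\eta_{H,j}$ at a general point of $M^s$.

\begin{lemma}\label{lem:lower}
We have $\zcl_s(M)\ge d$.
\end{lemma}

\begin{proof}
Some $d$ of the closed forms $\eta_{H,j}$ have a non-zero wedge product, and each of them vanishes on the diagonal. The space $M^s$ is itself the complement of a hyperplane arrangement, with logarithmic forms $\omega_H^{(j)}$. Brieskorn's theorem \cite{Bri}, \cite[\S5.4]{OT} says that the $\C$-algebra generated by these forms maps isomorphically to $\Ho^*(M^s;\C)$. So the product is non-zero in cohomology.
\end{proof}

For the upper bound, let $t=(t_{H,j})\in Z$, and define
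\[
U_j(t)=\{\lambda\in\C:\ 1-\lambda+\lambda\,t_{H,j}\ne0\ \text{ for all }H\in\calA\}.
\]
This is the plane with finitely many points removed, and it contains $0$ and $1$. If $t=f(x_1,\dots,x_s)$, then
\begin{equation}\label{eq:line}
\alpha_H\bigl((1-\lambda)x_1+\lambda x_j\bigr)=\alpha_H(x_1)\,(1-\lambda+\lambda\,t_{H,j}).
\end{equation}
So a path from $0$ to $1$ in $U_j(t)$ gives a path from $x_1$ to $x_j$ in $M$.

Let $\Gamma$ be the space of tuples $\gamma=(\gamma_2,\dots,\gamma_s)$ of paths from $0$ to $1$ in $\C$, with the uniform topology. Let $\Gamma(t)\subset\Gamma$ consist of the tuples such that $\gamma_j$ lies in $U_j(t)$ for all $j$. Put $\calP_t=\pi_0\Gamma(t)$.

\begin{lemma}\label{lem:sheaf}
The sets $\calP_t$ are non-empty, and they are the stalks of a weakly constructible sheaf $\calP$ on $Z$. If $\calP$ has a section over an open set $W$, then $f^{-1}(W)$ has a motion planner.
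\end{lemma}

\begin{proof}
The spaces $U_j(t)$ are connected and aspherical. So $\Gamma(t)$ is non-empty, and its components are weakly contractible.

For $\gamma\in\Gamma$, the set of $t$ with $\gamma\in\Gamma(t)$ is open. Over it we have the function $t\mapsto[\gamma]_t\in\calP_t$. Suppose that $[\gamma]_t=[\gamma']_t$. A homotopy between $\gamma$ and $\gamma'$ has compact image, so it also shows that $[\gamma]_{t'}=[\gamma']_{t'}$ for all $t'$ near $t$. Hence the functions that are locally of the form $[\gamma]$ form a sheaf $\calP$ with stalks $\calP_t$.

Stratify $Z$ according to which of the equations $t_{H,j}=t_{H',j}$ and $t_{H,j}=1$ hold. The punctures of $U_j(t)$ are the points $1/(1-t_{H,j})$ with $t_{H,j}\ne1$. Along a stratum they move continuously, and their number is constant. So over a stratum the family $U_j(t)$ is locally trivial relative to $\{0,1\}$, and $\calP$ is locally constant there.

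Now let $p$ be a section of $\calP$ over $W$, and put
\[
E=\{(t,\gamma)\in W\times\Gamma:\ \gamma\in\Gamma(t)\text{ and }[\gamma]_t=p(t)\}.
\]
Let $(t',\gamma')$ be close to a point $(t,\gamma)\in E$. Then the straight line homotopy from $\gamma'$ to $\gamma$ stays in $\Gamma(t')$, so $[\gamma']_{t'}=[\gamma]_{t'}=p(t')$. Thus $E$ is open in $W\times\Gamma$. It follows that $E\to W$ is a microfibration, meaning that homotopies of discs can be lifted for a short time.

The fibers of $E\to W$ are components of the spaces $\Gamma(t)$. A microfibration with weakly contractible fibers is a Serre fibration, by a lemma of Weiss \cite[Lemma 2.2]{Wei}. Since $W$ is triangulable and the fibers are weakly contractible, there is a continuous section $t\mapsto(t,\gamma^t)$. By \eqref{eq:line}, the paths
\[
\bigl(1-\gamma_j^{f(x)}\bigr)\,x_1+\gamma_j^{f(x)}\,x_j,\qquad 2\le j\le s,
\]
lie in $M$. They form a motion planner on $f^{-1}(W)$.
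\end{proof}

\begin{prop}\label{prop:equal}
We have $\zcl_s(M)=\TC_s(M)=d$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:lower} and \eqref{eq:bounds}, it is enough to show that $\TC_s(M)\le d$. For $d\ge2$ this follows from Proposition~\ref{prop:cover} and Lemma~\ref{lem:sheaf}.

Let us determine when $d\le 1$. If $\calA$ is empty, then $M$ is contractible and $\TC_s(M)=0$. If $H\in\calA$, then $\eta_{H,2},\dots,\eta_{H,s}$ are independent, so $d\ge s-1$. If $H\ne H'$ are both in $\calA$, then $\omega_H$ and $\omega_{H'}$ are linearly independent over $\C$. Hence the mixed component
\[
\omega_{H'}^{(1)}\wedge\omega_H^{(2)}-\omega_H^{(1)}\wedge\omega_{H'}^{(2)}
\]
of $\eta_{H,2}\wedge\eta_{H',2}$ is non-zero, and $d\ge2$. This leaves the case of one hyperplane and $s=2$. Then $M\simeq S^1$ and $\TC_2(M)=1=d$.
\end{proof}

To evaluate $d$ we use the geometric description of the Dilworth truncation.

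\begin{thm}[Lov\'asz \cite{Lov}]\label{thm:lovasz}
Let $(W_i)_{i\in I}$ be a finite family of non-zero subspaces of a finite-dimensional complex vector space. For a general linear hyperplane $N$,
\[
\dim\sum_{i\in I}(W_i\cap N)=\min_{I=I_1\sqcup\dots\sqcup I_m}\ \sum_{h=1}^m\Bigl(\dim\Bigl(\sum_{i\in I_h}W_i\Bigr)-1\Bigr),
\]
where the minimum is over partitions into non-empty blocks.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
By Proposition~\ref{prop:equal}, it only remains to calculate $d$. Suppose first that the functions $\alpha_H$ are linear. In the dual of $(\C^\ell)^s$, let $W_H$ be the span of $\alpha_H^{(1)},\dots,\alpha_H^{(s)}$. The annihilator $N$ of a general point $x=(x_1,\dots,x_s)$ is a general hyperplane in this dual space. The intersection $W_H\cap N$ is spanned by the covectors
\[
\frac{\alpha_H^{(j)}}{\alpha_H(x_j)}-\frac{\alpha_H^{(1)}}{\alpha_H(x_1)},\qquad 2\le j\le s,
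\]
which are the values of the forms $\eta_{H,j}$ at $x$. So $d=\dim\sum_H(W_H\cap N)$. For a subset $\calA_i\subset\calA$, the sum of the spaces $W_H$ with $H\in\calA_i$ has dimension $s\cdot\rk\calA_i$. Theorem~\ref{thm:lovasz} now gives \eqref{eq:formula}.

For a general $\calA$, the cone of $\calA$ is the arrangement in $\C\times\C^\ell$ formed by the hyperplane $z=0$ and the homogenizations of the members of $\calA$. Its complement is isomorphic to $\C^*\times M$, in such a way that its defining functions become $z$ and $z\alpha_H$. So the variety associated with the cone is isomorphic to $(\C^*)^{s-1}\times Z$, which has dimension $d+s-1$.
\end{proof}

\section{Further questions}\label{S:Further}

1. Let $\calA$ be a central complex hyperplane arrangement. Does \eqref{eq:formula} also give $\TC_s(M(\calA^n))$ for $n\ge2$? For the braid arrangement it does, by \cite{GG}. One could try to choose the sections of Proposition~\ref{prop:cover} compatibly with the deletion of punctures, using the retractive cubes of \cite{AS}.

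2. For $s=2$, the minimum in \eqref{eq:formula} is also the dimension of the amoeba of $M(\calA)$ \cite{DEPRY}. Is there a direct construction of motion planners that explains this? Our planners come from obstruction theory, and explicit ones would be of interest for $r$-configuration spaces as well.

3. What are the category and the topological complexity of the unordered $r$-configuration spaces? For $n=2$ these are the spaces of monic complex polynomials without roots of multiplicity $r$ or more. The argument of Section~\ref{S:Cat} is not equivariant, so it gives no bound for them.

\end{document}
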